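\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\slope}{\mathrm{slope}}
\newcommand{\Lines}{\mathcal{L}}
\newcommand{\Runs}{\mathcal{T}}

\begin{document}

\title{Around the Grid in Many Widths:\\
Weak $\eps$-Nets in the Plane Need $\eps^{-1}\log^{4-o(1)}\eps^{-1}$ Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct point sets in the plane for which every weak $\eps$-net for convex sets has size
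$\Omega\bigl(\eps^{-1}\log^4\eps^{-1}/(\log\log\eps^{-1})^3\bigr)$.
This improves the $\Omega(\eps^{-1}\log\eps^{-1})$ bound of Bukh, Matou\v{s}ek and Nivasch from 2009. In particular, the bound of the $\eps$-net theorem fails for convex sets already in the plane, even when the net may use arbitrary points. Our point set is the image of a high dimensional grid under a quadratic map. The map bends the lines of the grid into thin lenses, and the lenses meeting at a point have so many different widths that no point of the plane is deep in many of them. The proof is elementary and self-contained.
\end{abstract}

\section{Introduction}

\paragraph*{Notation.}
The constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute, unless stated otherwise. Logarithms are in base two. We write $\CH(S)$ for the convex hull of $S$, and $\det(u,v)=u_1v_2-u_2v_1$ for $u,v\in\R^2$.

\paragraph*{Weak $\eps$-nets.}
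A \emph{weak $\eps$-net} for a finite set $P\subset\R^d$ is a set of points of $\R^d$ that meets every convex set containing at least $\eps|P|$ points of $P$. Let $f_d(\eps)$ be the smallest size that suffices for every $P$. Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK92} proved that $f_d(\eps)$ is finite, and that $f_2(\eps)=O(\eps^{-2})$. Such nets are a main ingredient in the proof of the $(p,q)$-theorem \cite{AK92}. Rubin improved the planar bound to $O(\eps^{-3/2-\gamma})$ for every fixed $\gamma>0$ \cite{Rub22}, and also improved the exponent in higher dimensions \cite{Rub26}. For planar points in convex position, $O(\eps^{-1}\alpha(\eps^{-1}))$ points suffice, where $\alpha$ is the inverse Ackermann function \cite{AKNSS08}. The natural benchmark is the $\eps$-net theorem \cite{HW87}, which gives nets of size $O(\eps^{-1}\log\eps^{-1})$ for any family of ranges of bounded VC dimension.

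\paragraph*{Centerpoints, and nets from small samples.}
Har-Peled and Jones \cite{HJ20} considered two problems: computing centerpoints quickly in high dimensions, and reducing the cost of weak nets. For the first, a randomized polynomial time algorithm for exact centerpoints was recently given by Hajiaghayi \cite{Haj26}. For the second, in fixed dimension, Mustafa and Ray \cite{MR08} had shown that a sample of $O(\eps^{-1}\log\eps^{-1})$ points determines a weak net. Har-Peled and Jones showed that a sample of $O(\eps^{-1}\log^3\eps^{-1})$ points, with a constant polynomial in $d$, can replace the net if one is allowed adaptive separation queries. These results leave open whether the net itself can be as small as the sample.

\paragraph*{Lower bounds.}
Bukh, Matou\v{s}ek and Nivasch \cite{BMN11} proved that $f_d(\eps)=\Omega(\eps^{-1}\log^{d-1}\eps^{-1})$ for fixed $d$, using the stretched grid. In the plane this exactly matches the $\eps$-net theorem, and it is the best planar bound we are aware of. For a fixed small $\eps$, Matou\v{s}ek \cite{Mat02} proved that $f_d(\eps)\geq e^{\Omega(\sqrt d)}$. Lower bounds for weak nets are also the subject of a recent preprint of Bhore, Browne and Zheng \cite{BBZ26}. We do not use its results, and we have not made a detailed comparison with it.

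\paragraph*{Our results.}
\begin{enumerate}[label=(\Alph*),itemsep=2pt]
\item \textbf{A lower bound in the plane.} We prove that
\[
 f_2(\eps)=\Omega\left(\frac1\eps\cdot\frac{\log^4(1/\eps)}{(\log\log(1/\eps))^3}\right).
\]
See Theorem~\ref{thm:main}. Thus a planar weak net may have to be asymptotically larger than both of the samples mentioned above.

\item \textbf{Point sets with no sublinear net.} The bound follows from an $n$-point set for which more than $n/40$ points are needed to stab all the convex sets containing $\log^{4-o(1)}n$ of its points. See Theorem~\ref{thm:linear}.

\item \textbf{Piercing numbers and center nets.} The same bound holds for the gap between fractional and integral piercing of convex polygons, and for the center nets of \cite{HJ20}. See Section~\ref{sec:apps}.
\end{enumerate}
Our bound is still near linear, and we do not settle whether $f_2(\eps)=\eps^{-1-o(1)}$. The exponent $4$ is the best that our construction can give, see Lemma~\ref{lem:limit}.

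\paragraph*{Related constructions.}
Projecting a high dimensional grid generically to the plane is the approach of Alon \cite{Alo12} to lower bounds for $\eps$-nets for lines; see also \cite{BS18,HS26}. Forcing a net to pay separately for many scales is the principle behind the stretched grid \cite{BMN11}. Avoiding a net by cutting off one halfspace for each of its points is a standard device, see for example \cite{Mat02}. We add to these a quadratic perturbation of the projection, for which a grid of dimension $m$ produces about $m^4$ scales.

\paragraph*{Paper organization.}
Section~\ref{sec:background} collects three elementary facts. Section~\ref{sec:bend} turns a system of directions with many different widths into a point set that has no small weak net. Section~\ref{sec:widths} builds such a system and proves the main theorem. The applications are in Section~\ref{sec:apps}, and two deferred proofs are in Appendix~\ref{app:missing}.

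\section{Background}\label{sec:background}

\subsection{Depth and weak $\eps$-nets}

\begin{definition}
For a finite set $S\subset\R^2$ and a point $z\in\R^2$, let $\depth(z,S)$ be the minimum of $|H\cap S|$ over all closed halfplanes $H$ that contain $z$. It is zero if and only if $z\notin\CH(S)$.
\end{definition}

\begin{lemma}\label{lem:cut}
Let $S,W\subset\R^2$ be finite sets with $\sum_{z\in W}\depth(z,S)\leq|S|/2$. Then there is a subset $S'\subseteq S$ with $|S'|\geq|S|/2$ and $\CH(S')\cap W=\emptyset$.
\end{lemma}

\begin{proof}
For each $z\in W$, pick a closed halfplane $H_z\ni z$ that realizes its depth. The complement of $\bigcup_z H_z$ is convex, avoids $W$, and contains at least half of $S$.
\end{proof}

\subsection{Points on a parabola}

Let $o,U,V\in\R^2$ with $\det(V,U)\neq0$, and consider the parabola $\pi(t)=o+tV+t^2U$. Every point $z\in\R^2$ can be written uniquely as $z=\pi(t_0)+hU$. We call $t_0$ the \emph{position} of $z$, and $h$ its \emph{height}.

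\begin{lemma}\label{lem:parabola}
Let $S=\{\pi(\theta),\pi(\theta+1),\ldots,\pi(\theta+k-1)\}$ for some $\theta\in\R$, and let $z\in\CH(S)$ have position $t_0$ and height $h$. Then
\[
 \theta\leq t_0\leq\theta+k-1,\qquad 0\leq h\leq k^2/4,\qquad\text{and}\qquad \depth(z,S)\leq2\sqrt h+1.
\]
\end{lemma}

\begin{proof}
After an affine transformation, $\pi(t)=(t,t^2)$ and $z=(t_0,t_0^2+h)$. The first two claims hold since $z$ lies between the parabola and the chord from $\pi(\theta)$ to $\pi(\theta+k-1)$. The halfplane $\{(t,y): y\leq2t_0t-t_0^2+h\}$ contains $z$, and it contains $\pi(t)$ if and only if $|t-t_0|\leq\sqrt h$.
\end{proof}

\subsection{Generic projections}

\begin{lemma}[Proof in Appendix~\ref{app:generic}]\label{lem:generic}
Let $X$ be a finite set of points and $\Lines$ a finite set of lines in $\R^m$. The linear maps $A:\R^m\to\R^2$ with the following properties are dense.
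\begin{enumerate}[label=(\roman*),nosep]
\item $A$ is injective on $X$.
\item $A$ maps the lines of $\Lines$ to distinct lines, and non-parallel lines of $\Lines$ to non-parallel lines.
\item If the images of three lines of $\Lines$ have a common point, then so do the three lines.
\end{enumerate}
\end{lemma}

\section{Bending a grid}\label{sec:bend}

\subsection{Width systems}

\begin{definition}\label{def:system}
Let $k\geq2$ be an integer. A \emph{$k$-width system} in $\R^m$ consists of a linear map $A:\R^m\to\R^2$, a map $Q:\R^m\to\R^2$ whose two coordinates are quadratic forms, and disjoint sets $\Xi_1,\ldots,\Xi_k\subset\{0,1,\ldots,k\}^m$ of $k$ vectors each. The vectors of $\Xi=\bigcup_\sigma\Xi_\sigma$ are the \emph{directions}, and we require the following.
\begin{enumerate}[label=(W\arabic*),itemsep=1pt]
\item\label{w:sparse} Every direction has at most six nonzero coordinates, and one of them equals $1$. No two directions are parallel.
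\item\label{w:slope} For $\xi\in\Xi_\sigma$, we have $A\xi=\lambda(\xi)\cdot(1,\slope(\xi))$ with $\lambda(\xi)>0$ and $|\slope(\xi)-\sigma|<1/4$.
\item\label{w:width} The \emph{width}
\[
 w(\xi)=\frac{|\det(A\xi,Q(\xi))|}{\lambda(\xi)}
\]
of every direction is positive. For any two directions in the same set $\Xi_\sigma$, the larger width is more than three times the smaller one.
\end{enumerate}
\end{definition}

\paragraph*{Intuition.}
For a tiny $\delta>0$, the map $A+\delta Q$ sends a line with direction $\xi$ to a nearly straight parabola. Any $k$ consecutive grid points on the line span a thin lens, of vertical thickness about $k^2\delta w(\xi)$. A net point that sits on the image of a grid point lies in many lenses, but it removes only one point from each. To be deep in a lens, it has to move inside by a distance comparable to the thickness. It is then outside the thinner lenses, and still close to the boundary of the thicker ones. With $k$ different widths, either strategy removes only $O(1)$ points from an average lens that it competes for.

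\subsection{The construction}\label{sec:construction}

Fix a $k$-width system in $\R^m$. Let
\[
 N=12k^2,\qquad X=\{1,\ldots,N\}^m,\qquad\text{and}\qquad n=|X|=N^m.
\]
A \emph{run} is a set $\{x,x+\xi,\ldots,x+(k-1)\xi\}\subseteq X$ with $\xi\in\Xi$. Let $\Runs$ be the set of runs, and let $\Lines$ be the set of lines that they span. For a fixed direction $\xi$, each of its at most six nonzero coordinates rules out at most a $k^2/N=1/12$ fraction of the starting points $x\in X$. Since there are $k^2$ directions,
\begin{equation}\label{eq:runs}
 |\Runs|\geq k^2n/2 .
\end{equation}

Conditions \ref{w:slope} and \ref{w:width} are strict inequalities, so they survive a small perturbation of $A$. We may therefore assume that $A$ has the properties in Lemma~\ref{lem:generic}. Now fix $A$, and for a sufficiently small $\delta>0$ let
\[
 \Phi(x)=Ax+\delta Q(x)\qquad\text{and}\qquad P=\Phi(X).
\]
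As $A$ is injective on $X$, we have $|P|=n$. The \emph{lens} of a run $T$ is $\CH(\Phi(T))$.

\subsection{Analysis}

In the following, $O_*(\cdot)$ hides constants that may depend on the width system, but not on $\delta$ or on the point $z$ under consideration. For $z\in\R^2$, let $\Lines(z)$ be the set of lines of $\Lines$ that contain a run whose lens contains $z$. Our goal is to bound the \emph{load} of $z$, which is
\[
 \mathrm{load}(z)=\sum_{T\in\Runs}\depth\bigl(z,\Phi(T)\bigr).
\]

\subsubsection{A single line}

Let $B$ be the symmetric bilinear map with $B(x,x)=Q(x)$. For a line $\ell\in\Lines$ with direction $\xi$, and any point $y\in\ell$,
\begin{equation}\label{eq:parabola}
 \Phi(y+t\xi)=\Phi(y)+tV+t^2\delta Q(\xi),\qquad\text{where}\quad V=A\xi+2\delta B(y,\xi).
\end{equation}
By \ref{w:width}, $\det(V,Q(\xi))\neq0$ for small $\delta$, so $\Phi(\ell)$ is a parabola. Let $h_\ell(z)$ be the height of $z$ with respect to it. This is the unique number $h$ with $z-h\delta Q(\xi)\in\Phi(\ell)$, so it does not depend on the choice of $y$.

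\begin{lemma}\label{lem:line}
If $\ell\in\Lines(z)$, then $0\leq h_\ell(z)\leq k^2/4$, and the runs on $\ell$ contribute at most
\[
 k\cdot\min\Bigl(k,\ 2\sqrt{h_\ell(z)}+1\Bigr)
\]
to the load of $z$. The runs on the other lines contribute nothing.
\end{lemma}

\begin{proof}
One coordinate of $\xi$ equals $1$, so the parameters $t$ of the grid points on $\ell$ differ by integers. Hence at most $k$ runs on $\ell$ have a parameter range that contains the position of $z$. Apply Lemma~\ref{lem:parabola} to each run on $\ell$ whose lens contains $z$, and observe that a depth is never more than $k$.
\end{proof}

\subsubsection{A point in many lenses}

\begin{lemma}\label{lem:local}
The following holds for all sufficiently small $\delta$. If $|\Lines(z)|\geq3$, then the lines of $\Lines(z)$ have distinct directions. Furthermore, there is a vector $\zeta\in\R^2$ such that every line $\ell\in\Lines(z)$, with direction $\xi$, satisfies
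\begin{equation}\label{eq:height}
 \left|h_\ell(z)-\frac{|\zeta_2-\slope(\xi)\,\zeta_1|}{w(\xi)}\right|\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
The lens of a run $T$ lies within distance $O_*(\delta)$ of the segment $\CH(A(T))$. There are finitely many such segments, and they do not depend on $\delta$. By compactness, for small $\delta$, three lenses can have a common point only if the three segments do. By Lemma~\ref{lem:generic}(iii), every three lines of $\Lines(z)$ then have a common point. Two distinct lines meet at most once, so all the lines of $\Lines(z)$ pass through a single point $y\in\R^m$. In particular, their directions are distinct.

The point $y$ need not be a grid point, but it is one of the finitely many crossing points of $\Lines$. The point $z$ is within distance $O_*(\delta)$ of two non-parallel lines through $Ay$, and so it is within distance $O_*(\delta)$ of $Ay$. We can thus write
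\[
 z=\Phi(y)+\delta\zeta\qquad\text{with}\qquad\|\zeta\|=O_*(1).
\]
Consider $\ell\in\Lines(z)$ with direction $\xi$, parameterized from $y$ as in Eq.~\eqref{eq:parabola}. The position $t_0$ and the height $h$ of $z$ satisfy $\delta\zeta=t_0V+(t_0^2+h)\,\delta Q(\xi)$. Taking determinants with $Q(\xi)$ and with $V$ gives
\[
 t_0=\delta\,\frac{\det(\zeta,Q(\xi))}{\det(V,Q(\xi))}=O_*(\delta)
 \qquad\text{and}\qquad
 t_0^2+h=\frac{\det(V,\zeta)}{\det(V,Q(\xi))}.
\]
Since $V=A\xi+O_*(\delta)$, it follows that
\[
 h=\frac{\det(A\xi,\zeta)}{\det(A\xi,Q(\xi))}+O_*(\delta).
\]
Finally, $\det(A\xi,\zeta)=\lambda(\xi)\bigl(\zeta_2-\slope(\xi)\zeta_1\bigr)$ and $h\geq0$. Taking absolute values yields Eq.~\eqref{eq:height} for small $\delta$.
\end{proof}

\begin{lemma}\label{lem:load}
For all sufficiently small $\delta$, every point $z\in\R^2$ has $\mathrm{load}(z)\leq10k^3$.
\end{lemma}

\begin{proof}
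If $|\Lines(z)|\leq2$, the load is at most $2k^2$ by Lemma~\ref{lem:line}. Otherwise, let $\zeta$ be the vector from Lemma~\ref{lem:local}. Each direction is used by at most one line of $\Lines(z)$, and we bound the contribution of each set $\Xi_\sigma$ separately. Let $H_\sigma=|\zeta_2-\sigma\zeta_1|$.

There is at most one integer $\sigma$ with $H_\sigma<|\zeta_1|/2$. Its $k$ directions contribute at most $k\cdot k^2=k^3$.

Consider any other $\sigma$. For $\xi\in\Xi_\sigma$, condition \ref{w:slope} gives $|\slope(\xi)-\sigma|\cdot|\zeta_1|\leq|\zeta_1|/4\leq H_\sigma/2$. Set $\rho(\xi)=H_\sigma/w(\xi)$. If $\xi$ is the direction of a line $\ell\in\Lines(z)$, then Eq.~\eqref{eq:height} implies
\[
 \tfrac12\rho(\xi)-1\leq h_\ell(z)\leq\tfrac32\rho(\xi)+1 .
\]
As $h_\ell(z)\leq k^2/4$, the first inequality gives $\rho(\xi)\leq k^2/2+2\leq k^2$. The second gives $2\sqrt{h_\ell(z)}+1\leq3+\sqrt{6\rho(\xi)}$. By \ref{w:width}, the values $\rho(\xi)$ for $\xi\in\Xi_\sigma$, listed in decreasing order, drop by a factor of at least three at each step. By Lemma~\ref{lem:line}, the contribution of $\Xi_\sigma$ is therefore at most
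\[
 k\sum_{\xi\in\Xi_\sigma:\ \rho(\xi)\leq k^2}\Bigl(3+\sqrt{6\rho(\xi)}\Bigr)
 \leq k\left(3k+\frac{\sqrt6\,k}{1-1/\sqrt3}\right)\leq9k^2 .
\]
Summing over the $k$ values of $\sigma$, the load is at most $k^3+9k^3$.
\end{proof}

\subsection{From a width system to a lower bound}

\begin{lemma}\label{lem:reduction}
Suppose that there is a $k$-width system in $\R^m$, and let $n=(12k^2)^m$. Then there is a set $P$ of $n$ points in the plane such that every weak $\frac{k}{2n}$-net for $P$ has more than $n/40$ points.
\end{lemma}

\begin{proof}
Let $P$ be the set constructed in Section~\ref{sec:construction}, and let $W\subset\R^2$ be any set of at most $n/40$ points. By Lemma~\ref{lem:load} and Eq.~\eqref{eq:runs},
\[
 \frac1{|\Runs|}\sum_{T\in\Runs}\ \sum_{z\in W}\depth\bigl(z,\Phi(T)\bigr)
 =\frac1{|\Runs|}\sum_{z\in W}\mathrm{load}(z)
 \leq\frac{(n/40)\cdot10k^3}{k^2n/2}=\frac k2 .
\]
So for some run $T$ the inner sum is at most $k/2$. By Lemma~\ref{lem:cut}, there are at least $k/2$ points of $\Phi(T)\subseteq P$ whose convex hull avoids $W$. Thus $W$ is not a weak $\frac k{2n}$-net.
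\end{proof}

\section{Many widths in few dimensions}\label{sec:widths}

It remains to find a $k$-width system whose dimension is small compared to $k$.

\subsection{The construction}

\paragraph*{Intuition.}
The obvious choice is a vertical perturbation $Q$. The width is then the absolute value of a quadratic form in $\xi$, which provides about $m^2$ scales. Instead, we let $Q(\xi)$ point along the vector $(1,\sigma)$, which is \emph{almost parallel} to $A\xi$. The width becomes the size of $Q(\xi)$ times the tiny angle between $A\xi$ and $(1,\sigma)$. The size is a quadratic form, and has about $m^2$ scales. The angle is a ratio of two linear forms, and has about $m^2$ scales of its own. We control the two by disjoint groups of coordinates, so the numbers of scales multiply.

\paragraph*{The system in detail.}
For an integer $s\geq2$, let
\[
 R=\lceil\log s\rceil,\qquad\Gamma=4^R,\qquad k=s^4R,\qquad\text{and}\qquad m=6s.
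\]
The indices $b,c,i,j$ below range over $\{0,\ldots,s-1\}$. Split the coordinates of a point $x\in\R^m$ into $2s$ vectors $p_i,g_c\in\R^2$ and $2s$ numbers $\alpha_j,\beta_b\in\R$. Define
\[
 Ax=4^{k+1}\sum_i\Gamma^{-s^3i}\,p_i+\Bigl(0,\ \sum_j\Gamma^{s^2j}\alpha_j\Bigr)
 \qquad\text{and}\qquad
 Q(x)=\Bigl(\sum_b\Gamma^{b}\beta_b\Bigr)\Bigl(\sum_c\Gamma^{sc}g_c\Bigr).
\]
For $\sigma\in\{1,\ldots,k\}$, the set $\Xi_\sigma$ has one vector for every choice of $b,c,i,j$ and of $r\in\{0,\ldots,R-1\}$. Its nonzero coordinates are
\begin{equation}\label{eq:direction}
 p_i=(1,\sigma),\qquad g_c=(1,\sigma),\qquad\alpha_j=4^r,\qquad\text{and}\qquad\beta_b=1 .
\end{equation}

\subsection{Correctness}

\begin{lemma}\label{lem:system}
The above is a $k$-width system in $\R^{6s}$, with $k=s^4\lceil\log s\rceil$.
\end{lemma}

\begin{proof}
The parameters $\sigma,r,b,c,i,j$ can be read off from the vector in Eq.~\eqref{eq:direction}. So the sets $\Xi_\sigma$ are disjoint, and each has $s^4R=k$ vectors. All entries are at most $k$, since $4^r<s^2$. Each vector has six nonzero coordinates, and its $\beta$-part is a standard basis vector. Hence two parallel directions are equal, and \ref{w:sparse} holds.

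Let $\xi$ be the vector in Eq.~\eqref{eq:direction}, and let
\[
 e=r+R\bigl(b+sc+s^2j+s^3i\bigr).
\]
As $\xi$ ranges over $\Xi_\sigma$, the number $e$ takes each value in $\{0,\ldots,k-1\}$ exactly once. We have
\[
 \lambda(\xi)=4^{k+1}\Gamma^{-s^3i},\qquad
 \slope(\xi)=\sigma+\frac{4^r\,\Gamma^{s^2j+s^3i}}{4^{k+1}},\qquad\text{and}\qquad
 Q(\xi)=\Gamma^{b+sc}\,(1,\sigma).
\]
In particular, $0<\slope(\xi)-\sigma\leq4^{e-k-1}\leq1/16$, which proves \ref{w:slope}. Furthermore,
\[
 w(\xi)=\Bigl|\det\bigl((1,\slope(\xi)),\,Q(\xi)\bigr)\Bigr|
 =\Gamma^{b+sc}\bigl(\slope(\xi)-\sigma\bigr)=4^{e-k-1}.
\]
The widths in $\Xi_\sigma$ are distinct powers of four, which proves \ref{w:width}.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:linear}
For an integer $s\geq2$, let $k=s^4\lceil\log s\rceil$ and $n=(12k^2)^{6s}$, so that
\[
 k=\Theta\bigl(\log^4n/(\log\log n)^3\bigr).
\]
There is a set $P$ of $n$ points in the plane such that more than $n/40$ points are needed to stab all the convex sets that contain at least $k/2$ points of $P$.
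\end{theorem}

\begin{proof}
Combine Lemmas~\ref{lem:reduction} and~\ref{lem:system}. The estimate for $k$ holds since $\log n=\Theta(s\log s)$.
\end{proof}

\begin{theorem}\label{thm:main}
For every sufficiently small $\eps>0$, there is a finite set $P\subset\Z^2$, with no three points on a line, such that every weak $\eps$-net for $P$ has size
\[
 \Omega\left(\frac1\eps\cdot\frac{\log^4(1/\eps)}{(\log\log(1/\eps))^3}\right).
\]
\end{theorem}

\begin{proof}
Let $k_s$ and $n_s$ be the parameters in Theorem~\ref{thm:linear}, and let $\eps_s=k_s/(2n_s)$. Then $\log(1/\eps_s)=\Theta(s\log s)$. Choose the largest $s$ with $\eps_s\geq\eps$. Since $\eps_{s+1}<\eps$, we have $\log(1/\eps)=\Theta(s\log s)$, and so
\[
 k_s=\Theta\bigl(\log^4(1/\eps)/(\log\log(1/\eps))^3\bigr).
\]
Let $P$ be the union of $u=\lfloor\eps_s/\eps\rfloor\geq\eps_s/(2\eps)$ translates of the set from Theorem~\ref{thm:linear}, with pairwise disjoint convex hulls. We have $\eps|P|=\eps un_s\leq k_s/2$. Hence a weak $\eps$-net for $P$ stabs the convex hull of every subset of at least $k_s/2$ points of a translate. It therefore has more than $n_s/40$ points in the convex hull of each translate, and its size exceeds
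\[
 \frac{un_s}{40}\geq\frac{\eps_sn_s}{80\eps}=\frac{k_s}{160\eps}.
\]

We claim that the same bound holds for every sufficiently small perturbation of $P$. Otherwise, there are labeled point sets $P_1,P_2,\ldots$ converging to $P$, each with a weak $\eps$-net of size at most $k_s/(160\eps)$. We may assume that the nets lie in a bounded region. Passing to a subsequence, they have the same size and converge pointwise to a set $W$. Fix any set of at least $\eps|P|$ labels. One of the net points lies in the convex hull of the points with these labels for infinitely many terms of the sequence, and so this also holds in the limit. Thus $W$ is a weak $\eps$-net for $P$, a contradiction. To finish, perturb $P$ to a rational point set with no three points on a line, and scale it.
\end{proof}

A larger exponent cannot come from a better width system.

\begin{lemma}[Proof in Appendix~\ref{app:limit}]\label{lem:limit}
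Every $k$-width system in $\R^m$ has $k=O\bigl(m^4\log^2(mk)\bigr)$.
\end{lemma}

We do not know whether $f_2(\eps)=\eps^{-1}\log^{4+o(1)}\eps^{-1}$.

\section{Applications: Piercing numbers and center nets}\label{sec:apps}

\subsection{Fractional and integral piercing}

The \emph{piercing number} of a finite family of sets is the smallest number of points that meet all of its members. The \emph{fractional piercing number} is the smallest total weight of a finite nonnegatively weighted point set that gives each member weight at least one. For families of bounded VC dimension, the $\eps$-net theorem shows that the two differ by at most a logarithmic factor.

\begin{corollary}
For every sufficiently large $r$, there is a finite family of convex polygons in the plane with fractional piercing number at most $r$, and piercing number $\Omega\bigl(r\log^4r/(\log\log r)^3\bigr)$.
\end{corollary}

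\begin{proof}
Let $P$ be the set from Theorem~\ref{thm:main} for $\eps=1/r$, and take the convex hulls of all its subsets with at least $|P|/r$ points. Giving weight $r/|P|$ to each point of $P$ is a fractional piercing of total weight $r$. A set that pierces the family is a weak $\eps$-net for $P$.
\end{proof}

\subsection{Center nets}

For $\alpha>0$, a set $W$ is an \emph{$(\eps,\alpha)$-center net} for $P$ \cite{HJ20} if, for every convex set $C$ with $|C\cap P|\geq\eps|P|$, some point $z\in W$ has $\depth(z,C\cap P)\geq\alpha|C\cap P|$.

\begin{corollary}
For the set $P$ of Theorem~\ref{thm:main} and every $\alpha>0$, every $(\eps,\alpha)$-center net has size $\Omega\bigl(\eps^{-1}\log^4\eps^{-1}/(\log\log\eps^{-1})^3\bigr)$.
\end{corollary}

\begin{proof}
A point of positive depth in $C\cap P$ lies in $C$. So a center net is a weak $\eps$-net.
\end{proof}

\appendix

\section{Missing proofs}\label{app:missing}

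\subsection{Proof of Lemma~\ref{lem:generic}}\label{app:generic}

We show that each of the finitely many ways to fail forces a nonzero polynomial in the entries of $A$ to vanish. This proves the lemma, as the common nonvanishing set of finitely many nonzero polynomials is dense.

If $a\neq0$, then $\|Aa\|^2$ is a nonzero polynomial. If $a$ and $a'$ are linearly independent, then so is $\det(Aa,Aa')$. This gives (i). It also gives (ii): for two non-parallel lines use their directions, and for two parallel lines $x+\R\xi$ and $x'+\R\xi$ use $\xi$ and $x-x'$.

For (iii), let $\ell_i=x_i+\R\xi_i$, for $i=1,2,3$, be lines of $\Lines$ with no common point. By (ii), we may assume that no two of them are parallel. The points $z$ of $A\ell_i$ satisfy the equation $\det(A\xi_i,z)=\det(A\xi_i,Ax_i)$. If the three images have a common point, then the $3\times3$ determinant $F(A)$ of these equations vanishes. Conversely, $F(A)\neq0$ if the images are three lines, and two of them cross at a single point that is not on the third. So it suffices to exhibit one such $A$.

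Suppose first that two of the lines, say $\ell_1$ and $\ell_2$, meet at a point $p$. Then $p\notin\ell_3$, so the pairs $(\xi_1,\xi_2)$ and $(\xi_3,p-x_3)$ are both linearly independent. Any $A$ that keeps both pairs independent will do.

Otherwise the lines are pairwise skew. Pick a point $p\in\ell_1$. The plane spanned by $p$ and $\ell_3$ does not contain $\ell_2$, so there is a point $p'\in\ell_2$ outside it. Let $v=p'-p$. The triple $(\xi_1,\xi_2,v)$ is linearly independent since $\ell_1$ and $\ell_2$ are skew, and the triple $(\xi_3,p-x_3,v)$ is linearly independent by the choice of $p'$. Hence there is a map $A$ with $Av=0$ that keeps both pairs $(\xi_1,\xi_2)$ and $(\xi_3,p-x_3)$ independent. For this map, $A\ell_1$ and $A\ell_2$ cross at the single point $Ap=Ap'$, which is not on $A\ell_3$. \qed

\subsection{Proof of Lemma~\ref{lem:limit}}\label{app:limit}

We first claim that the absolute values of a real linear form on $\{0,\ldots,H\}^M$ meet only $O(M\log(2MH))$ of the dyadic ranges $[2^a,2^{a+1})$, for $a\in\Z$. Take every other range among those that are met, and pick one vector for each. Suppose that this gives $t$ vectors. Their absolute values grow by a factor of at least two at each step, so the form takes distinct values on their $2^t$ subset sums. These sums lie in $\{0,\ldots,tH\}^M$. Hence $2^t\leq(tH+1)^M$, and the claim follows.

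The quantity $\lambda(\xi)$ is a linear form in the $m$ coordinates of $\xi$, which are at most $k$. The quantity $\det(A\xi,Q(\xi))$ is a linear form in the at most $m^3$ cubic monomials in these coordinates, which are at most $k^3$. So the two quantities, in absolute value, fall into $O(m^4\log^2(mk))$ pairs of dyadic ranges. Two directions with the same pair have widths within a factor of four. By \ref{w:width}, at most two of the $k$ directions in $\Xi_1$ have the same pair. \qed

\end{document}
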